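\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\tR}{\mathtt{R}}
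\newcommand{\tM}{\mathtt{M}}
\newcommand{\tB}{\mathtt{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bdry}{\partial_\infty\Gamma}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Anosov surface groups]{Anosov surface groups and proper affine actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Theorems of Mess and Labourie prevent a cocompact Fuchsian group from being the linear part of a proper affine action. We show that this obstruction is exceptional. A quasi-Fuchsian representation is the linear part of a proper affine action on some representation of $\SL_2(\C)$ if and only if it is not Fuchsian. Such actions exist for all Zariski dense Anosov surface groups in complex semisimple groups, and for all Zariski dense Borel Anosov surface groups in real rank at least three.

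We also define Margulis invariants of higher order. With them we prove that, up to semisimplification, every Anosov representation of a closed surface group gives the linear part of a proper affine action. For Fuchsian groups this happens already on $\R^{3,3}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

The Auslander conjecture predicts that closed complete affine manifolds have virtually polycyclic fundamental groups. Answering a question of Milnor \cite{Milnor}, Margulis \cite{Margulis} showed that compactness cannot be dropped: non-abelian free groups act properly on $\R^3$. His method was carried to many other linear parts by Abels--Margulis--Soifer \cite{AMS} and Smilga \cite{Smilga}.

Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two. Danciger--Gu\'eritaud--Kassel \cite{DGK} found proper affine actions of $\Gamma$, starting in dimension six. The next problem is to identify the possible linear parts. Suppose $\sG$ is a semisimple real algebraic group. We say that $\rho:\Gamma\to\sG$ \emph{has a proper affine deformation} if there are an algebraic representation $\tR:\sG\to\GL(\sV)$ and a proper affine action of $\Gamma$ on $\sV$ whose linear part is $\tR\circ\rho$.

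The first results on this problem were obstructions. Mess \cite{Mess} and Goldman--Margulis \cite{GM} excluded Fuchsian linear parts on $\R^3$, and Labourie \cite{Lab01} excluded them on every irreducible representation of $\SL_2(\R)$. Danciger--Zhang \cite{DZ} and Labourie \cite{Lab22} excluded Hitchin linear parts on $\R^n$. Ghosh \cite{Ghosh} studied Fuchsian linear parts on $\fsl_n(\R)$, excluded a large family of cocycles, and asked which cocycles give proper actions. Further obstructions are due to Sambarino \cite{Samba}. On the positive side, Bridgeman--Canary--Sambarino \cite{BCS} recently produced proper actions on $\fsl_2(\C)$ for the non-Fuchsian quasi-Fuchsian groups which are moderately bent. Our first result settles the problem on the whole quasi-Fuchsian space.

\begin{theorem}[see Corollary \ref{cor.qf}]
A quasi-Fuchsian representation $\Gamma\to\SL_2(\C)$ has a proper affine deformation if and only if it is not Fuchsian.
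\end{theorem}

Complex groups are always regarded as real algebraic groups, both for representations and for Zariski density. The existence statement above is a case of the following one.

\begin{theorem}[see Theorem \ref{thm.semisimple}]\label{thm.introA}
Suppose $\rho:\Gamma\to\sG$ is Zariski dense and Anosov with respect to a nonempty set $\theta$ of simple restricted roots. Then $\rho$ has a proper affine deformation in each of the following cases:
\begin{enumerate}
\item $\sG$ is a complex group,
\item $\theta$ contains two roots which are neither equal nor exchanged by the opposition involution.
\end{enumerate}
\end{theorem}

The second case covers every Zariski dense Borel Anosov representation in real rank at least three. No positivity is assumed, and $\rho$ need not be a deformation of a Fuchsian representation.

The linear part of an affine action need not be completely reducible. If we prescribe only its composition factors, then no obstruction is left among Anosov representations.

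\begin{theorem}[see Theorem \ref{thm.all}]\label{thm.introB}
Suppose $\rho:\Gamma\to\sG$ is any Anosov representation. Then there are an algebraic representation $\tR$ of $\sG$ and a proper affine action of $\Gamma$ whose linear part has semisimplification $\tR\circ\rho$. This action preserves a flat pseudo-Riemannian metric.
\end{theorem}

In particular, the Mess--Labourie obstruction disappears under non-split extensions. One extension is enough.

\begin{proposition}[see Proposition \ref{prop.six}]
For every Fuchsian representation $\rho$, there is a proper isometric action of $\Gamma$ on $\R^{3,3}$ whose linear part is an extension of $\mathrm{Ad}\circ\rho$ by itself.
\end{proposition}

Margulis invariants are first derivatives of length functions \cite{GM,Ghosh,Samba}, and they extend to geodesic currents \cite{Lab01,GLM}. To prove Theorem \ref{thm.introA} we must show that no nonzero current kills all of them. Such a current would cross each closed geodesic with the same distribution of cross ratios in the two directions. We localize this identity along a homoclinic geodesic, differentiate it in the flag manifold, and reach a contradiction at an extreme value of the cross ratio. For Theorem \ref{thm.introB} we realize the higher derivatives of length functions as invariants of affine actions. Analyticity then turns any sufficiently flexible family through $\rho$ into a proper action.

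The representations $\tR$ come from compactness arguments, and we have no bound on their dimensions. In particular, we do not decide which quasi-Fuchsian groups act properly on $\fsl_2(\C)$ itself. Our quotients are noncompact, so they say nothing about the Auslander conjecture. We also leave open the real cases that Theorem \ref{thm.introA} misses.

\begin{question}
Suppose $\sG$ is simple and not locally isomorphic to $\SL_2(\R)$. Does every Zariski dense Anosov representation $\Gamma\to\sG$ have a proper affine deformation?
\end{question}

\subsection{Plan of the paper}
Section \ref{sec.prelim} collects facts about currents and Anosov representations. In Section \ref{sec.def} we attach an affine action to a deformation of any order, and give a sufficient condition for its properness. Section \ref{sec.inv} contains the main work. In subsection \ref{sec.CR} we express Margulis invariants as moments of cross ratios, in subsection \ref{sec.NC} we show that these moments cannot all vanish, and in subsection \ref{sec.bend} we estimate the second invariant of a bending. The results stated above are deduced in Section \ref{sec.proper}.

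\section{Preliminaries}\label{sec.prelim}

\subsection{Geodesics and currents}
We fix a hyperbolic surface $\Sigma=\Gamma\backslash\HH$ and a point $o\in\HH$. For $\gamma\neq1$ we write $|\gamma|=d(o,\gamma o)$, and we denote by $\ell(\gamma)$ the translation length and by $\gamma_\pm\in\bdry$ the attracting and repelling points. The points $\gamma_+$ and $\gamma_-$ never lie in the same $\Gamma$-orbit.

Let $\cG$ be the space of oriented geodesics $p=(p_-,p_+)$ of $\HH$. Two geodesics are \emph{linked} if they cross transversally. In that case we put $\epsilon(p,q)=1$ or $-1$, according as $p_-$ lies to the right or to the left of $q$. Otherwise we put $\epsilon(p,q)=0$.

A \emph{current} is a $\Gamma$-invariant positive Radon measure on $\cG$. Currents correspond to finite measures on $T^1\Sigma$ invariant under the geodesic flow, and those of mass one form a compact set. Each $\gamma\neq1$ defines a current $\mu_\gamma$ of mass $\ell(\gamma)$.

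\subsection{Anosov representations}
Let $\sE$ be a Euclidean or Hermitian vector space over $\K=\R$ or $\C$. The logarithm of the spectral radius of $g\in\End(\sE)$ is denoted by $\lambda(g)$. A representation $\rho:\Gamma\to\GL(\sE)$ is \emph{projective Anosov} if the ratio of the first two singular values of $\rho(\gamma)$ grows at least exponentially with $|\gamma|$. This property passes to duals, complex conjugates and tensor products.

\begin{theorem}[\cite{Lab06,GW,GGKW,BPS}]\label{thm.anosov}
Projective Anosov representations form an open subset of $\mathsf{Hom}(\Gamma,\GL(\sE))$. For each of them there are continuous equivariant maps $\xi$ and $\xi^*$, from $\bdry$ to the lines and to the hyperplanes of $\sE$, such that:
\begin{enumerate}
\item $\xi(x)\subset\xi^*(y)$ if and only if $x=y$,
\item for $\gamma\neq1$, the matrix $\rho(\gamma)$ is proximal, with attracting line $\xi(\gamma_+)$ and repelling hyperplane $\xi^*(\gamma_-)$,
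\item if $\gamma_no\to x$ and $\gamma_n^{-1}o\to y$, then every limit of $\rho(\gamma_n)/\|\rho(\gamma_n)\|$ has image $\xi(x)$ and kernel $\xi^*(y)$.
\end{enumerate}
\end{theorem}

By passing to subsequences in (1) and (3), we obtain for each $L$ a constant $C$ such that
\begin{equation}\label{eq.mult}
\begin{aligned}
\|\rho(g)\|\,\|\rho(h)\|&\leq C\|\rho(gh)\| &&\text{if } d(go,[o,gho])\leq L,\\
\|\rho(g)\|\,\|v\|&\leq C\|\rho(g)v\| &&\text{if } v\in\xi(x)\text{ and } d(go,[o,gx))\leq L.
\end{aligned}
\end{equation}
For $p\in\cG$, we denote by $\Pi_p$ the projection onto $\xi(p_+)$ along $\xi^*(p_-)$.

Now let $\sG$ be the group of real points of a connected semisimple algebraic group. A nonempty set $\theta$ of simple restricted roots determines opposite parabolic subgroups $\sP^\pm$. For each simple root $\alpha$ we fix a proximal irreducible representation $\tR_\alpha$ whose highest weight $\omega_\alpha$ is a positive integral multiple of the corresponding fundamental weight \cite{Tits}. If $\sG$ is complex, we may take $\tR_\alpha$ to be holomorphic and proximal over $\C$.

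A representation $\rho:\Gamma\to\sG$ is \emph{$\theta$-Anosov} exactly when $\tR_\alpha\circ\rho$ is projective Anosov for all $\alpha\in\theta$. It then has injective, transverse limit maps $\xi^\pm:\bdry\to\sG/\sP^\pm$, which induce the limit maps of each $\tR_\alpha\circ\rho$. Moreover, $\xi^+(\gamma_+)$ is an attracting fixed point of $\rho(\gamma)$. See \cite{GW,GGKW} for these facts.

\section{Affine deformations}\label{sec.def}

\subsection{Actions on jets}
Suppose $\sH\subset\GL(\sE)$ is a closed subgroup with real Lie algebra $\fh$.

\begin{definition}
A deformation of order $k$ of $\rho:\Gamma\to\sH$ assigns to each $\gamma$ a smooth germ $s\mapsto\rho_s(\gamma)\in\sH$, such that $\rho_0=\rho$ and
\[\rho_s(\gamma\eta)=\rho_s(\gamma)\rho_s(\eta)+O(s^{k+1})\quad\text{for all }\gamma,\eta\in\Gamma.\]
Its jet action is the action on $\fh_k:=\fh\otimes\R[s]/(s^k)$ given by
\[\gamma\cdot A:=\rho_s(\gamma)A\rho_s(\gamma)^{-1}+\big(\partial_s\rho_s(\gamma)\big)\rho_s(\gamma)^{-1}\mod s^k.\]
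\end{definition}

This is the usual formula for a gauge transformation, and the Leibniz rule shows that it defines an affine action. For $k=1$ it is the action on $\fh$ associated to a cocycle.

\begin{remark}\label{rem.jet}
The linear part preserves the subspaces $s^j\fh_k$, and acts by $\mathrm{Ad}\circ\rho$ on their successive quotients. Suppose $\fh$ has an invariant nondegenerate symmetric form $\tB$. Then the coefficient of $s^{k-1}$ in $\tB(A,A')$ is an invariant nondegenerate symmetric form on $\fh_k$. It has split signature when $k$ is even.
\end{remark}

\subsection{Higher Margulis invariants}

\begin{definition}
Suppose $\rho_s$ is a deformation of order $k$ of a projective Anosov representation. The Margulis invariants of $\gamma\neq1$ are the numbers
\[\tM_j(\gamma):=\left.\frac{d^j}{ds^j}\right|_{s=0}\lambda(\rho_s(\gamma)),\qquad 1\leq j\leq k.\]
\end{definition}

\begin{proposition}\label{prop.criterion}
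Consider finitely many deformations of finite order, each of a projective Anosov representation. Suppose there is $\delta>0$ such that every $\gamma\neq1$ satisfies $|\tM_j(\gamma)|\geq\delta\ell(\gamma)$ for some Margulis invariant of one of these deformations. Then the product of their jet actions is proper.
\end{proposition}

\begin{proof}
Otherwise there are distinct elements $\gamma_n$ which send a bounded sequence of points to a bounded sequence. After extracting a subsequence and multiplying on the left by a fixed element, we may assume that $\gamma_no\to x$ and $\gamma_n^{-1}o\to y$ with $x\neq y$. Then $\ell(\gamma_n)\to\infty$. So it suffices to show, in each factor, that the invariants $\tM_j(\gamma_n)$ are bounded.

For $A\in\fh_k$, viewed as a polynomial of degree less than $k$, let $b_A$ solve $\partial_sb_A=Ab_A$ with $b_A(0)=1$. If $A'=\gamma\cdot A$, then $\rho_s(\gamma)b_A(s)\rho(\gamma)^{-1}$ solves the equation of $b_{A'}$ up to $O(s^k)$. Hence
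\[\rho_s(\gamma)=b_{A'}(s)\,\rho(\gamma)\,b_A(s)^{-1}+O(s^{k+1}).\]
It follows that the $k$-jets at $0$ of the curves $\rho_s(\gamma_n)/\|\rho(\gamma_n)\|$ are bounded. By Theorem \ref{thm.anosov}, their values at $0$ accumulate only on rank one matrices whose image is not contained in their kernel. The function $\lambda$ is smooth near such a matrix. Rescaling changes $\lambda$ by a constant, so the chain rule bounds $\tM_j(\gamma_n)$.
\end{proof}

\section{Affine invariants}\label{sec.inv}

\subsection{Cross ratios and Margulis invariants}\label{sec.CR}
Suppose $\rho_i:\Gamma\to\GL(\sE_i)$, for $1\leq i\leq r$, are projective Anosov representations over the same field $\K$. We define $z=(z_1,\dots,z_r):\cG\times\cG\to\K^r$ by
\begin{equation}\label{eq.cr}
z_i(p,q):=\tr(\Pi^i_p\Pi^i_q)=\frac{\langle p_-,q_+\rangle_i\,\langle q_-,p_+\rangle_i}{\langle p_-,p_+\rangle_i\,\langle q_-,q_+\rangle_i}.
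\end{equation}
Here $\langle y,x\rangle_i$ pairs a linear form whose kernel is $\xi^*_i(y)$ with a vector spanning $\xi_i(x)$. The map $z$ is continuous and $\Gamma$-invariant. On linked pairs it is bounded, by cocompactness, and its coordinates do not vanish. If $p$ and $q$ share an endpoint, then $z(p,q)$ equals $\zero=(0,\dots,0)$ or $\one=(1,\dots,1)$.

\begin{definition}
Suppose $\mu$ is a current and $c\neq1$ has axis $q$. The measure $\epsilon(p,q)\,d\mu(p)$ descends to the quotient by $\langle c\rangle$ of the set of geodesics linked with $q$. We denote its image under $z(\cdot,q)$ by $\beta_c(\mu)$. We say that $\mu$ is detected if, for some $c$, this signed measure is not supported on $\{\zero,\one\}$.
\end{definition}

Each $\beta_c(\mu)$ is finite and compactly supported. The identity \eqref{eq.moment} below is a form of the classical formula for the derivative of a length function along a twist (see Goldman \cite{Goldman}).

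\begin{proposition}\label{prop.detect}
Suppose every nonzero current is detected. Then $\Gamma$ has a proper affine action whose linear part is a finite sum of modules $\End(\sE)$, where each $\sE$ is a tensor product of copies of the $\sE_i$ and their conjugates.
\end{proposition}

\begin{proof}
Suppose $F$ is a polynomial in $z,\bar z$ which vanishes at $\zero$ and $\one$. Choose a continuous compactly supported function $\tau$ on the axis $q$ of $c$, whose $\langle c\rangle$-translates sum to one. Then
\[\int F\,d\beta_c(\mu)=\int_{\cG}\epsilon(p,q)\,\tau(p\cap q)\,F(z(p,q))\,d\mu(p).\]
The integrand, extended by zero, is continuous and compactly supported. So this number depends continuously on $\mu$.

By the Stone--Weierstrass theorem, for each nonzero $\mu$ it is nonzero for some $F$ and some primitive $c$. By compactness, there are finitely many pairs $(F,c)$ and a constant $\delta>0$ such that each $\gamma\neq1$ satisfies $|\int F\,d\beta_c(\mu_\gamma)|\geq\delta\ell(\gamma)$ for one of them.

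Let $m$ be a monomial of such an $F$. It is nonconstant, so $m(z(p,q))=\tr(\Pi^\sE_p\Pi^\sE_q)$ for a projective Anosov tensor product $\rho_\sE:\Gamma\to\GL(\sE)$ as in the statement. Choose a point $o'$ on no translate of the axis of $c$. For $\zeta\in\K$ we put
\[u(\gamma):=\zeta\sum\pm\,\Pi^\sE_{q'},\]
where $q'$ runs over the translates of that axis crossed by $[o',\gamma o']$, with the sign of the crossing. This is a cocycle, so $e^{su(\gamma)}\rho_\sE(\gamma)$ is a deformation of order one.

If $p$ is the axis of $\gamma$, then $\tM_1(\gamma)=\re\tr(\Pi^\sE_pu(\gamma))$. Moving $o'$ changes $u$ by a coboundary and does not affect this trace. We move $o'$ onto $p$, or next to $p$ if $p$ is one of the lines $q'$, and obtain
\begin{equation}\label{eq.moment}
\tM_1(\gamma)=\re\Big(\zeta\int m\,d\beta_c(\mu_\gamma)\Big).
\end{equation}
We let $\zeta$ run over a real basis of $\K$, and apply Proposition \ref{prop.criterion} to the finitely many deformations so obtained.
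\end{proof}

\subsection{Detection of currents}\label{sec.NC}
In this subsection $\rho:\Gamma\to\sG$ is Zariski dense and $\theta$-Anosov, with $\theta=\{\alpha_1,\dots,\alpha_r\}$. We take $\tR_i=\tR_{\alpha_i}$, $\omega_i=\omega_{\alpha_i}$ and $\rho_i=\tR_i\circ\rho$.

The projections $\Pi^i$ make sense for any transverse pair in $\sG/\sP^-\times\sG/\sP^+$. Thus $z(p,q)$ extends smoothly when $\xi^+(q_+)$ is replaced by any flag transverse to $\xi^-(q_-)$. Let $\Pi^i_0$ be the projections of the standard pair, and let $\sN$ be the unipotent radical of $\sP^+$.

\begin{definition}
A covector $\re\sum_i\zeta_i\,dz_i/z_i$ at a point of $(\K^*)^r$ is regular if no nontrivial element of $\sN$ fixes the linear form on $\fg$ given by
\[\chi_\zeta(X):=\re\sum_i\zeta_i\tr\big(d\tR_i(X)\,\Pi^i_0\big).\]
\end{definition}

We fix a nonzero current $\mu$, with support $K$. For $q\in\cG$ we put
\[\cQ(q):=\overline{\{z(p,q)\mid p\in K\text{ is linked with }q\}}.\]
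Given $a\neq1$, we write $q_h:=(a_-,ha_+)$ for $h\in\Gamma$. So $q_1$ is the axis of $a$, and both ends of $q_h$ are asymptotic to translates of $q_1$. Since $\Gamma$ acts minimally on $\bdry$, the translates of the geodesics $q_h$ are dense in $\cG$. We also fix a finite generating set $T$ of $\Gamma$ containing $1$.

\begin{proposition}\label{prop.key}
Suppose there are $a\neq1$, $f\in\Gamma$, a point $w\in\cQ(q_f)\cap(\K^*)^r$, and a smooth real function $\varphi$ near $w$, such that:
\begin{enumerate}
\item $w\neq\one$, and $w\notin\cQ(q_h)$ for all $h\in T$,
\item the restriction of $\varphi$ to $\cQ(q_f)$ has a local maximum at $w$,
\item $d_w\varphi$ is regular.
\end{enumerate}
Then $\mu$ is detected.
\end{proposition}

\begin{proof}
Assume that $\mu$ is not detected. We replace $\varphi$ by $\varphi-|z-w|^2$. We choose a closed ball $B\subset(\K^*)^r$ around $w$ which misses $\one$ and the sets $\cQ(q_h)$ for $h\in T$, and such that $w$ is the only maximum of $\varphi$ on $B\cap\cQ(q_f)$. In the first three steps, $F$ is any smooth function supported in $B$.

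\emph{Step 1: homoclinic geodesics.} For $q\in\cG$, let $K(q)$ be the set of $p\in K$ which meet $q$ and satisfy $z(p,q)\in B$. Such a $p$ is linked with $q$, because $\zero,\one\notin B$. As $q$ varies, its tangent vectors at these crossing points form a compact subset of $T^1\Sigma$. This subset misses the closed orbit of $a$, since $1\in T$. So for each $D$ there is an $L$ with the following property:
\begin{itemize}
\item[$(*)$] if $q$ follows a translate of $q_1$ within distance $D$, in the same direction, for time $L$ before and after a point, then no element of $K(q)$ crosses $q$ at that point.
\end{itemize}
In particular each $K(q_h)$ is compact. Let $U_h$ be a compact neighborhood of it consisting of geodesics linked with $q_h$, chosen empty if $K(q_h)$ is empty. We define a continuous function on $\cG$ by
\[\Phi_h(q):=\int_{U_h}\epsilon(p,q_h)\,F(z(p,q))\,d\mu(p).\]

The axis $r_n$ of $c_n:=ha^n$ converges to $q_h$. One period of $r_n$ runs from near $o$ to near $c_no$, at bounded distance from $hq_1$. By $(*)$, each element of $K(r_n)$ has a $\langle c_n\rangle$-translate which crosses $r_n$ in a fixed ball. Limits of such translates lie in $K(q_h)$, and $\ell(c_n)\to\infty$. Hence for large $n$ each $\langle c_n\rangle$-orbit in $K(r_n)$ meets $U_h$ exactly once, and $\epsilon(\cdot,r_n)=\epsilon(\cdot,q_h)$ on $U_h$. Therefore $\Phi_h(r_n)=\int F\,d\beta_{c_n}(\mu)=0$. In the limit we obtain
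\begin{equation}\label{eq.homoclinic}
\int_\cG\epsilon(p,q_h)\,F(z(p,q_h))\,d\mu(p)=0\quad\text{for all }h\in\Gamma.
\end{equation}

\emph{Step 2: concatenation.} Let $S:=\{h\in\Gamma\mid K(q_h)=\emptyset\}$, which contains $T$. Suppose $g\in\Gamma$ and $h\in S$. The geodesic $q_{ga^nh}$ converges to $q_g$, and its translate by $(ga^n)^{-1}$ converges to $q_h$. It follows $q_1$ until it passes near $o$, then $gq_1$ until it passes near $ga^no$, and then $ga^nhq_1$.

By $(*)$, the elements of $K(q_{ga^nh})$ cross it at bounded distance from $o$ or from $ga^no$. The latter is impossible for large $n$, because a limit would give an element of $K(q_h)$. Thus $K(q_{ga^nh})\subset U_g$ for large $n$. Taking $g=f$ and using \eqref{eq.homoclinic}, we get
\begin{equation}\label{eq.zeros}
\Phi_f(q_{fa^nh})=0\quad\text{for }h\in S\text{ and }n\text{ large}.
\end{equation}

Taking $g\in S$ instead, we get $ga^nh\in S$ for large $n$. The identity lies in the Zariski closure of $\{\rho(a)^n\mid n\geq n_0\}$, for any $n_0$. So the Zariski closure of $\rho(S)$ is a semigroup, and hence a group. As it contains $\rho(T)$, it equals $\sG$.

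\emph{Step 3: flatness.} In $\Phi_f(q_f)$ we replace the flag $\xi^+(fa_+)$ by $\rho(f)x$. This gives a smooth function $\phi_F(x)$, defined for $x\in\sG/\sP^+$ near $\xi^+(a_+)$. We claim that its Taylor series at that point vanishes.

The exponential map identifies the flags transverse to $\xi^-(a_-)$ with a vector space whose origin is $\xi^+(a_+)$. There $\rho(a)$ acts by an invertible linear map $A$ of spectral radius less than one. By Step 2 the set $\xi^+(Sa_+)$ is Zariski dense in this space. By \eqref{eq.zeros}, each of its points $x$ satisfies $\phi_F(A^nx)=0$ for large $n$.

Suppose the Taylor series has a nonzero homogeneous term, of degree $d$. For $M\geq d$, let $P$ be the Taylor polynomial of degree $M$. The norm of $P\circ A^n$ is at least a constant times $\|A^{-1}\|^{-dn}$. On the other hand $(\phi_F-P)(A^nx)=O(\|A^n\|^{M+1})$, which is negligible in comparison if $M$ is large. So any limit of $P\circ A^n/\|P\circ A^n\|$ is a nonzero polynomial vanishing on $\xi^+(Sa_+)$. This contradiction proves the claim.

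\emph{Step 4: concentration at $w$.} We take $F=\psi e^{t\varphi}$, where $\psi\geq0$ is supported in $B$ and equals one near $w$. Let $Z_t$ be the mass of the measure $F(z(p,q_f))\,d\mu(p)$ on $U_f$, and let $\nu_t$ be this measure divided by $Z_t$. Since $w\in\cQ(q_f)$, we have $t^{-1}\log Z_t\to\varphi(w)$ as $t\to+\infty$. Along a subsequence, $\nu_t$ converges to a probability measure $\nu$ supported on $\{p\in U_f\mid z(p,q_f)=w\}$.

Let $\nabla(p)$ be the differential of $\varphi(z(p,q_f))$ with respect to the variable $x$ of Step 3. Fix a tangent vector $v$ and an integer $j\geq0$. We divide the identity $\partial_v^j\phi_F=0$ by $t^jZ_t$. The terms containing a derivative of $\psi$ are exponentially small, and the other terms of lower degree in $t$ are $O(1/t)$. Hence
\[\int\epsilon(p,q_f)\,\big(\nabla(p)v\big)^j\,d\nu(p)=0.\]
So the restrictions of $\nu$ to $\{\epsilon=1\}$ and to $\{\epsilon=-1\}$ have images under $\nabla$ with the same moments. These images are compactly supported, so they are equal, and they are not both zero. We conclude that the support of $\nu$ contains $p$ and $p'$ with
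\[\epsilon(p,q_f)=-\epsilon(p',q_f)\quad\text{and}\quad\nabla(p)=\nabla(p').\]

Write $d_w\varphi=\re\sum\zeta_i\,dz_i/z_i$. By \eqref{eq.cr}, moving the flag $\xi^+(fa_+)$ along $X\in\fg$ changes $\varphi(z(p,q_f))$ at the rate
\[\re\sum_i\zeta_i\Big[\tr\big(d\tR_i(X)\,\Pi^i_{(p_-,fa_+)}\big)-\tr\big(d\tR_i(X)\,\Pi^i_{q_f}\big)\Big].\]
After a conjugation, $(\xi^-(p_-),\xi^+(fa_+))$ is the standard pair. Then $\xi^-(p'_-)=n\,\xi^-(p_-)$ for some $n\in\sN$, and the equality $\nabla(p)=\nabla(p')$ says that $n$ fixes $\chi_\zeta$. By regularity $n=1$, so $p_-=p'_-$. But these points lie on opposite sides of $q_f$, a contradiction.
\end{proof}

The last two steps are in the spirit of the local support theorems for Radon transforms \cite{BQ}, with regularity in the role of the Bolker condition. We now verify the hypotheses in two situations.

\begin{proposition}\label{prop.complex}
Suppose $\sG$ is complex, $r=1$ and $\tR_1$ is holomorphic. Then $\mu$ is detected.
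\end{proposition}

\begin{proof}
For $\zeta\neq0$, the form $\chi_\zeta$ is Killing dual to a nonzero complex multiple of the vector dual to $\omega_1$. No root of $\sN$ vanishes on this vector. Hence every nonzero covector is regular.

By Prasad--Rapinchuk \cite{PR}, a Zariski dense subgroup of a semisimple real algebraic group contains an element which generates a Zariski dense subgroup of a maximal torus. We choose $a$ so that $\rho(a)$ is such an element. Then no nontrivial holomorphic character of that torus is real at $\rho(a)$.

We claim that if $\phi$ is a nonconstant holomorphic germ at $\xi^+(a_+)$, then the restriction of $\im\phi$ to the limit set has no local extremum at $\xi^+(a_+)$. We use the linear coordinates of Step 3, and assume $\phi(0)=0$. The map $A$ is diagonalizable. Expanding $\phi$ in monomials, we find $0<\varrho<1$ such that
\[\phi(A^nx)=\varrho^n\Big(\sum_\kappa\kappa^n\phi_\kappa(x)+o(1)\Big).\]
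The sum is finite, and $\sum\phi_\kappa$ is a nonconstant holomorphic polynomial. The numbers $\kappa$ have modulus one. They differ from $1$, since $\varrho\kappa$ is the value at $\rho(a)$ of a product of negative roots.

By Zariski density, there is a limit point $x$ with $\im\sum\phi_\kappa(x)\neq0$. The sequence $\im\sum\kappa^n\phi_\kappa(x)$ is then almost periodic, nonzero and of mean zero. So its upper limit is positive and its lower limit is negative. Since the points $A^nx$ lie in the limit set, the claim follows.

Let $m$ be the supremum of $|\im z(p,q)|$ over all linked pairs with $p\in K$. For a linked pair, $z(p,q)$ is a nonconstant holomorphic function of the flag $\xi^+(q_+)$, and being linked is an open condition. So the claim shows that $m>0$, and that $m$ is not attained by a pair with $q_+\in\Gamma a_+$.

The closure of the orbit of $q_h$ in $T^1\Sigma$ consists of this orbit and the closed orbit of $a$. By compactness, $|\im z|<m$ on $\cQ(q_h)$ for each $h$. Choose $m'\in(0,m)$ which bounds $|\im z|$ on $\cQ(q_h)$ for all $h\in T$. By density of the translates of the $q_f$, there is $f$ such that $|\im z|$ exceeds $m'$ somewhere on $\cQ(q_f)$. We apply Proposition \ref{prop.key} with $\varphi=|\im z|$, and with $w$ a maximum of $\varphi$ on $\cQ(q_f)$.
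\end{proof}

\begin{proposition}\label{prop.tworoots}
Suppose $\K=\R$, $r=2$, and $\alpha_2\notin\{\alpha_1,\iota\alpha_1\}$, where $\iota$ is the opposition involution. Then $\mu$ is detected.
\end{proposition}

\begin{proof}
Put $\ell_i(\gamma):=\lambda(\rho_i(\gamma))+\lambda(\rho_i(\gamma^{-1}))>0$. This is the value of $\omega_i+\iota\omega_i$ on the Jordan projection of $\rho(\gamma)$. These two linear forms are not proportional, and the limit cone of a Zariski dense subgroup has nonempty interior \cite{Benoist}. So the ratio $\ell_2/\ell_1$ is not constant on $\Gamma\setminus\{1\}$.

Fix $p\in K$ and $q_-\neq p_\pm$. Let $q_+$ tend to $p_-$, from the side on which $p$ and $q$ are linked. Both coordinates of $z(p,q)$ tend to zero. Along a subsequence, $\log|z_2|/\log|z_1|$ tends to some $t_0\in[0,\infty]$. Exchanging the two indices if necessary, we find $a\neq1$ and an irrational $t$ with $\ell_2(a)/\ell_1(a)<t<t_0$. We put
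\[\varphi:=t\log|z_1|-\log|z_2|.\]
By the choice of $t$, this function is not bounded above on the values of $z$ at linked pairs with $p\in K$.

The differential of $\varphi$ is regular. Indeed $\chi_\zeta=t\omega_1-\omega_2$. On the coroot of any root of $\sN$, the weights $\omega_1$ and $\omega_2$ take rational values which are not both zero. So $\chi_\zeta$ vanishes on none of these coroots.

Next we estimate $\varphi$ along $q_h$. Put $N_i(g):=\log\|\rho_i(g)\|+\log\|\rho_i(g^{-1})\|$, and use unit vectors and unit linear forms in \eqref{eq.cr}. Suppose $go$ is at bounded distance from the center of the triangle $(o,x,y)$. Applying \eqref{eq.mult} to $\rho_i$ and to its dual, we get
\[-\log|\langle y,x\rangle_i|=N_i(g)+O(1).\]
Suppose $p$ is linked with $q_h$, and translate their crossing point to bounded distance from $o$. The denominators in \eqref{eq.cr} are then bounded away from zero. The centers attached to the two numerators lie near the translated geodesic $q_h$. Up to bounded factors and inversion, the corresponding elements $g$ have the form $a^n$ or $a^nha^{n'}$ with $n,n'\geq0$. By \eqref{eq.mult} again, there is an integer $n(p)\geq0$ such that
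\[-\log|z_i(p,q_h)|=n(p)\,\ell_i(a)+O(1)\quad\text{for }i=1,2,\]
with constants independent of $p$.

Thus $\varphi(z(p,q_h))=n(p)(\ell_2(a)-t\ell_1(a))+O(1)$, and the coefficient of $n(p)$ is negative. It follows that $\cQ(q_h)\setminus\{\zero\}$ lies in $(\R^*)^2$, and that $\varphi$ attains a maximum on this set whenever it is nonempty. By density, we can choose $f$ such that the maximum for $q_f$ is positive and exceeds the maxima for all $h\in T$. Proposition \ref{prop.key} applies at a point $w$ where it is attained.
\end{proof}

\subsection{The second invariant of a bending}\label{sec.bend}
In this subsection $\rho:\Gamma\to\sG$ is an arbitrary Anosov representation. We will bend it against an auxiliary orthogonal representation, supplied by the next lemma.

\begin{lemma}\label{lem.unitary}
Suppose $c\in\Gamma$ represents a nonseparating simple closed curve, and $J\subset\Gamma\setminus\langle c\rangle$ is finite. Then there are a Euclidean space $\sW$, a unit vector $e\in\sW$, and an analytic family $(\sigma_t)_{t\in\R}$ of orthogonal representations of $\Gamma$ on $\sW$, such that:
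\begin{enumerate}
\item $\sigma_0$ is trivial, and $\sigma_t(c)e=e$ for all $t$,
\item $\langle e,\sigma_1(g)e\rangle=0$ for all $g\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma_2=\langle x,y,x',y'\mid[x,y]=[x',y']\rangle$. The group $\Gamma$ is isomorphic to the kernel of a map from $\Gamma_2$ onto a finite cyclic group which kills $x$, $y$ and $y'$. In this cover $x$ is simple and nonseparating. All such curves are equivalent under homeomorphisms, so we may assume $c=x$.

Consider the retractions $\pi_n$ of $\Gamma_2$ onto the free group $\langle x,y\rangle$ which send $x'$ and $y'$ to the conjugates of $x$ and $y$ by $[x,y]^n$. By Baumslag \cite{Baumslag}, any given nontrivial element survives under $\pi_n$ for large $n$. We apply this to the commutators $[g,c]$, and find $n$ such that $\pi_n(g)\notin\langle x\rangle$ for all $g\in J$.

By Hall \cite{Hall}, some finite index subgroup of $\langle x,y\rangle$ contains $x$ and misses $\pi_n(J)$. Let $\sW$ be the complex permutation module on its cosets, viewed as a Euclidean space, and let $e$ be the trivial coset. The generators act by $\exp X$ and $\exp Y$, where $X$ and $Y$ are skew-Hermitian and $Xe=0$. We define $\sigma_t$ by composing $\pi_n$ with $x\mapsto\exp(tX)$, $y\mapsto\exp(tY)$.
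\end{proof}

\begin{proposition}\label{prop.bend}
There are an algebraic representation $\tR$ of $\sG$, a number $\delta>0$, and an analytic family $\varrho_{s,t}$ of real projective Anosov representations, defined on an open rectangle containing $\{0\}\times[0,1]$, such that $\varrho_{0,0}=\tR\circ\rho$ and
\[\left.\frac{d^2}{ds^2}\right|_{s=0}\lambda(\varrho_{s,1}(\gamma))\geq\delta\ell(\gamma)\quad\text{for all }\gamma\neq1.\]
\end{proposition}

\begin{proof}
Choose a real $\sG$-module $\sE_1$ on which $\rho$ is projective Anosov. Then $\rho$ is also projective Anosov on $\End(\sE_1)$. It preserves the trace form $\tB$ there, so that $\xi^*(x)=\xi(x)^\perp$. Let $\hat x$ span the line $\xi(x)\subset\End(\sE_1)$. We work in $\sE:=\End(\sE_1)^{\otimes4}$, and keep the letters $\rho$ and $\tB$ for the induced action and form. For $p,q,q'\in\cG$ we put
\[v_q:=\frac{(\hat q_+\otimes\hat q_-)^{\otimes2}}{\tB(\hat q_+,\hat q_-)^2}\in\sE,\qquad m(p;q,q'):=\tB(v_{q'},\Pi_pv_q).\]
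Then $v_{\gamma q}=\rho(\gamma)v_q$, and
\[m(p;q,q)=\left(\frac{\tB(\hat p_-,\hat q_+)\tB(\hat p_-,\hat q_-)\tB(\hat p_+,\hat q_+)\tB(\hat p_+,\hat q_-)}{\tB(\hat p_-,\hat p_+)^2\,\tB(\hat q_-,\hat q_+)^2}\right)^2\]
is positive whenever $p$ and $q$ are linked.

\emph{Bending along one curve.} Let $c$, $\sW$, $e$ and $\sigma_t$ be as in Lemma \ref{lem.unitary}, with $J$ to be chosen. If $q$ is the translate by $g$ of the axis of $c$, we put $e_q:=\sigma_t(g)e$. We define an endomorphism of $\sE\oplus\sW$ by
\[H_q(v,v'):=\big(\langle e_q,v'\rangle v_q,\ \tB(v_q,v)e_q\big).\]
Fix a point $o'$ on none of these translates. Let $q_1,\dots,q_n$ be those crossed by $[o',\gamma o']$, in order and with signs $\epsilon_i$, and put $T_i:=\epsilon_iH_{q_i}$. Since the translates are disjoint, the formula
\[\rho^c_{s,t}(\gamma):=e^{sT_1}\cdots e^{sT_n}\,(\rho\oplus\sigma_t)(\gamma)\]
defines a representation. It is a bending in the sense of Johnson--Millson \cite{JM}.

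The norm $\|\rho(\gamma)\|$ grows exponentially with $|\gamma|$, and $\sigma_t$ is orthogonal. So $\rho\oplus\sigma_t$ is projective Anosov. By openness, so is $\rho^c_{s,t}$ on a rectangle as in the statement.

\emph{The second derivative.} We take $t=1$. Moving $o'$ conjugates $\rho^c_{s,1}$. If the axis $p$ of $\gamma$ is linked with no translate, then $\lambda(\rho^c_{s,1}(\gamma))$ is constant. Otherwise we put $o'$ on $p$, and continue the numbering by $q_{i+n}:=\gamma q_i$.

Let $g:=(\rho\oplus\sigma_1)(\gamma)$, with dominant eigenvalue $\kappa$, and let $U:=T_1+\dots+T_n$. Since $U$ exchanges $\sE$ and $\sW$, the first derivative of the dominant eigenvalue vanishes. The second order perturbation formula gives
\[\tM_2(\gamma)=\sum_{i\leq n}\tr(\Pi_pT_i^2)+2\sum_{i<j\leq n}\tr(\Pi_pT_iT_j)+2\sum_{l\geq1}\kappa^{-l}\tr(\Pi_pUg^lU).\]
We have $\kappa^{-l}g^lT_j\Pi_p=T_{j+ln}\Pi_p$. Writing $m_{ij}:=m(p;q_i,q_j)$, we obtain
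\begin{equation}\label{eq.second}
\tM_2(\gamma)=\sum_{i=1}^nm_{ii}+2\sum_{i=1}^n\sum_{j>i}\epsilon_i\epsilon_j\langle e_{q_i},e_{q_j}\rangle\,m_{ij}.
\end{equation}

\emph{The double sum.} Choose $g_i$ which sends the axis of $c$ to $q_i$, with $g_io$ at bounded distance from $p\cap q_i$. Then the vector $\rho(g_i)^{-1}\Pi_pv_{q_i}$ is bounded, and $\rho(g_j)^{-1}v_{q_j}$ does not depend on $j$. For $j>i$, the point $g_i^{-1}g_jo$ lies near the ray $[o,g_i^{-1}p_+)$. So \eqref{eq.mult} gives
\[|m_{ij}|\leq C\|\rho(g_j)^{-1}\Pi_pv_{q_i}\|\leq C'\|\rho(g_i^{-1}g_j)\|^{-1}.\]
This decays exponentially with the distance between the two crossing points. Distinct crossing points are a definite distance apart. None of these constants depends on $\gamma$ or on $J$.

We take $J:=\{h\notin\langle c\rangle\mid|h|\leq L\}$. Then the terms with $|g_i^{-1}g_j|\leq L$ vanish. Hence, for any given $\delta'>0$, the double sum in \eqref{eq.second} is at most $\delta'\ell(\gamma)$ in absolute value once $L$ is large.

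\emph{Filling.} Choose finitely many nonseparating simple closed geodesics $c$ which fill $\Sigma$. By compactness, there is a length such that every geodesic segment of that length crosses one of them at an angle bounded away from $0$ and $\pi$. At such a crossing $m_{ii}$ is bounded below. So the first sums in \eqref{eq.second}, added over all these curves, are at least $2\delta\ell(\gamma)$, for some $\delta>0$ independent of $L$. We take $L$ large and put $\varrho_{s,t}:=\bigotimes_c\rho^c_{s,t}$. The result follows, since $\lambda$ is additive under tensor products and each $\sigma_0$ is trivial.
\end{proof}

\section{Proper affine actions}\label{sec.proper}

\subsection{Semisimple linear parts}

\begin{theorem}\label{thm.semisimple}
Suppose $\rho:\Gamma\to\sG$ is Zariski dense and $\theta$-Anosov. Suppose also that $\sG$ is complex, or that $\theta$ contains roots $\alpha_1$ and $\alpha_2$ with $\alpha_2\notin\{\alpha_1,\iota\alpha_1\}$. Then $\rho$ has a proper affine deformation.
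\end{theorem}

\begin{proof}
We replace $\theta$ by one of its roots in the first case, and by $\{\alpha_1,\alpha_2\}$ in the second. Every nonzero current is detected, by Proposition \ref{prop.complex} or Proposition \ref{prop.tworoots}. The modules produced by Proposition \ref{prop.detect} are algebraic representations of the real group $\sG$.
\end{proof}

The next proposition is Labourie's theorem \cite{Lab01} when $\sV$ is irreducible. The passage to reducible $\sV$ uses standard arguments (compare \cite{GLM,Ghosh,Samba}), and we include it for completeness.

\begin{proposition}\label{prop.mess}
A discrete faithful representation $\rho:\Gamma\to\SL_2(\R)$ has no proper affine deformation.
\end{proposition}

\begin{proof}
Suppose $\Gamma$ acts affinely on an $\SL_2(\R)$-module $\sV$, with linear part given by $\rho$. The diagonal subgroup $a_t=\exp(tH)$ defines a transitive Anosov flow on $Y:=\rho(\Gamma)\backslash\SL_2(\R)$. We split $\sV=\sV^+\oplus\sV^0\oplus\sV^-$ by the signs of the eigenvalues of $H$.

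Choose a smooth equivariant map $\sigma:\SL_2(\R)\to\sV$. For a left invariant vector field $X$, the function $w_X(g):=g^{-1}(X\sigma)(g)$ descends to $Y$. Its Haar average is a Lie algebra cocycle in $X$. By Whitehead's lemma this average equals $Xv$ for some $v\in\sV$. So the $\sV^0$-component $f$ of $w_H$ has average zero.

We claim that $0$ lies in the convex hull of the averages of $f$ over periodic orbits. Otherwise some linear form $\alpha$ is nonnegative on all these averages and positive on one of them. By the nonnegative Liv\v sic theorem \cite{LT}, the function $\alpha\circ f$ is cohomologous to a continuous nonnegative function. That function has Haar average zero, so it vanishes, a contradiction.

Hence $0$ is a convex combination of finitely many periodic averages. By the specification property, there are arbitrarily long orbit segments which shadow these orbits in the given proportions, with bounded transition times. The integrals of $f$ over these segments are bounded. For such a segment, from $g$ to $ga_t$, we have
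\[g^{-1}\big(\sigma(ga_t)-\sigma(g)\big)=\int_0^ta_\tau\,w_H(ga_\tau)\,d\tau=a_tv^++v^0+v^-,\]
with $v^\pm\in\sV^\pm$ and $v^0\in\sV^0$ bounded. We may write $ga_t=\rho(\gamma)g'$, with $g$ and $g'$ in a fixed compact set. Then $\gamma$ sends the bounded point $\sigma(g')-g'v^+$ to the bounded point $\sigma(g)+g(v^0+v^-)$. Since $|\gamma|\to\infty$ with $t$, the action is not proper.
\end{proof}

\begin{corollary}\label{cor.qf}
A quasi-Fuchsian representation $\rho:\Gamma\to\SL_2(\C)$ has a proper affine deformation if and only if it is not Fuchsian.
\end{corollary}

\begin{proof}
If $\rho$ is Fuchsian, we restrict to a conjugate of $\SL_2(\R)$ and use Proposition \ref{prop.mess}. Otherwise $\rho(\Gamma)$ is nonelementary and preserves no circle. It is therefore Zariski dense in the real group $\SL_2(\C)$, and Theorem \ref{thm.semisimple} applies.
\end{proof}

\subsection{A criterion for analytic families}
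Suppose $P$ is a connected real analytic manifold, and $(\varrho_b)_{b\in P}$ is an analytic family of projective Anosov representations into a closed subgroup $\sH\subset\GL(\sE)$. Let $\mathcal{L}$ be the closure in $C^\infty(P)$ of the set of functions
\[b\mapsto\lambda(\varrho_b(\gamma))/\ell(\gamma),\qquad\gamma\neq1.\]

\begin{theorem}\label{thm.family}
Suppose $\mathcal{L}$ contains no constant function. Then for every $b_0\in P$, the representation $\varrho_{b_0}$ has a deformation of finite order in $\sH$ whose jet action is proper.
\end{theorem}

\begin{proof}
Near any point of $P$, the family extends holomorphically to a polydisc, after complexifying $\sE$ if it is real. By openness we may assume that the extension is projective Anosov. Each $\lambda(\varrho_b(\gamma))$ is then pluriharmonic. On a smaller polydisc its absolute value is at most $C\ell(\gamma)$, with $C$ independent of $\gamma$. By Montel's theorem, $\mathcal{L}$ is compact and consists of analytic functions.

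We take analytic coordinates $x_1,\dots,x_m$ centered at $b_0$. Since $P$ is connected, each element of $\mathcal{L}$ has a nonzero Taylor coefficient of positive degree. By compactness, there are $k$ and $\delta>0$ such that each element has a coefficient of degree between $1$ and $k$ whose absolute value is at least $\delta$.

Put $N:=(k+1)^m$, and consider the curve $x_i=s^{N+(k+1)^{i-1}}$. Distinct monomials of degree at most $k$ become distinct powers of $s$, with exponents below $(k+1)N$. All other monomials have larger exponents. So the deformation of order $(k+1)N$ along this curve satisfies the hypothesis of Proposition \ref{prop.criterion}.
\end{proof}

\subsection{Deformation of surface groups}

\begin{theorem}\label{thm.all}
Suppose $\rho:\Gamma\to\sG$ is Anosov. Then $\Gamma$ acts properly and isometrically on a flat pseudo-Euclidean space, with a linear part whose semisimplification is the composition of $\rho$ with an algebraic representation of $\sG$.
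\end{theorem}

\begin{proof}
Consider the family of Proposition \ref{prop.bend}, and let $\sH$ be the ambient general linear group. Every element of $\mathcal{L}$ has second derivative in $s$ at least $\delta$ at the point $(0,1)$. So none of them is constant. We apply Theorem \ref{thm.family} at the point $(0,0)$. By Remark \ref{rem.jet}, applied to the trace form, the resulting proper action is isometric. The semisimplification of its linear part is a sum of copies of $\mathrm{Ad}\circ\tR\circ\rho$, or of its semisimplification if this module is not completely reducible under $\Gamma$.
\end{proof}

\begin{remark}
The module $\mathrm{Ad}\circ\tR\circ\rho$ is completely reducible whenever the Zariski closure of $\rho(\Gamma)$ is reductive. For other $\rho$, Theorems \ref{thm.introB} and \ref{thm.all} are to be read as an equality of composition factors.
\end{remark}

For Fuchsian groups we can be explicit, by the convexity of length functions.

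\begin{proposition}\label{prop.six}
Suppose $\rho:\Gamma\to\SL_2(\R)$ is discrete and faithful. Then $\Gamma$ acts properly and isometrically on $\R^{3,3}$, with a linear part which is an extension of $\mathrm{Ad}\circ\rho$ by itself.
\end{proposition}

\begin{proof}
Let $\rho_s$ be a smooth lift of a nonconstant Weil--Petersson geodesic through $\rho$, with initial quadratic differential $\Phi$. Wolf \cite{Wolf} writes the second derivative of the length of any closed geodesic, simple or not, as a sum of two nonnegative integrals along it. The first integrand is a positive multiple of $(2-\Delta)^{-1}\|\Phi\|^2$. This is a positive continuous function on the surface, independent of the geodesic. Hence $\tM_2(\gamma)\geq\delta\ell(\gamma)$ for some $\delta>0$. By Proposition \ref{prop.criterion}, the jet action of order two on $\fsl_2(\R)\otimes\R[s]/(s^2)$ is proper. The remaining assertions follow from Remark \ref{rem.jet}.
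\end{proof}

By Proposition \ref{prop.mess}, this extension never splits.

\end{document}
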